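\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Oo}{\mathcal O}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Bs}{Bs}
\DeclareMathOperator{\Sing}{Sing}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title{On varieties with the largest possible monodromy group}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Vanishing lattice, monodromy, arithmetic group, base locus}
\subjclass{14D05, 14C20, 32S30}

\begin{document}

\begin{abstract}
We determine the integral monodromy group of the hypersurface sections of
degree $d\ge2$ of an arbitrary smooth projective variety of odd dimension
$n\ge3$. Outside a short list of cases where it is finite, it is the largest
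group allowed by the Picard--Lefschetz formula; in particular, it is always
arithmetic. We obtain the same description for the hyperplane sections of
every smooth threefold with $h^0(\Oo(1))\ge373$.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a smooth complex projective variety of odd dimension
$n=2k+1\ge3$, let $L$ be a very ample line bundle on $X$, and let $Y\in|L|$
be smooth. The vanishing cycles form a set $\Delta$ of vectors of square~$2$
spanning a lattice $\Lambda\subset H_{2k}(Y,\Q)$, and the reflections in them
generate the \emph{monodromy group} $\Gamma$. These reflections act trivially
on $\Lambda^\vee/\Lambda$ and preserve the orientation of maximal negative
definite subspaces. The isometries with these two properties form a subgroup
$O^*(\Lambda)$ of finite index in $O(\Lambda)$. Let us say that $(X,L)$ has
\emph{maximal monodromy} if $\Lambda$ is indefinite and
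\[
\Gamma=O^*(\Lambda),\qquad
\Delta=\{v\in\Lambda\colon (v,v)=2,\ (v,\Lambda)=\Z\}.
\]

Deligne showed that $\Gamma$ is either finite or Zariski dense
\cite[4.4]{Weil2}. This leaves the question whether $\Gamma$ is
\emph{arithmetic}, that is, of finite index in $O(\Lambda)$. It is the case of
Lefschetz pencils in the arithmeticity question of Griffiths and Schmid
\cite{GS}, which has a negative answer for other families with orthogonal
monodromy (see, e.g., \cite{FMS}). We settle it for hypersurface sections of
every degree $d\ge2$.

\begin{theorem}\label{th:hyp}
Let $X\subset\PP^N$ be a smooth variety of odd dimension $n\ge3$ and let
$d\ge2$. Then $(X,\Oo_X(d))$ has maximal monodromy, with the following
exceptions, in which $\Gamma$ is finite:
\begin{enumerate}
\item $d=2$ and $X$ is a linear space, a quadric, or a $\PP^{n-1}$-scroll
over a curve;
\item $d=3$ and $X$ is a linear $\PP^3$.
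\end{enumerate}
\end{theorem}

For $d=1$ there are no products of sections to work with. On threefolds it
turns out to be enough that there are many sections.

\begin{theorem}\label{th:3folds}
Let $L$ be a very ample line bundle on a smooth projective threefold $X$, and
suppose that $h^0(L)\ge373$. If $H^0(\omega_X\otimes L)=0$, then $\Gamma$ is
finite; otherwise $(X,L)$ has maximal monodromy. In both cases $\Gamma$ is
arithmetic.
\end{theorem}

\begin{theorem}\label{th:nfolds}
Let $L$ be a very ample line bundle on a smooth projective variety $X$ of odd
dimension $n\ge3$ that is not covered by lines, and suppose that
$h^0(L)>\binom{5n-4}{n}$. If only finitely many prime divisors occur as
multiple components of members of $|L|$ \textup(for instance, if $L$ generates
the N\'eron--Severi group modulo torsion\textup), then $(X,L)$ has maximal
monodromy.
\end{theorem}

The closest earlier result is Beauville's computation of the monodromy of
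hypersurfaces and complete intersections in projective space \cite{Beauville}.
It rests on a theorem of Ebeling \cite{Eb84}, applied to a member of the
family that has an exceptional unimodal singularity. The same argument works
on any $X$ if $L$ is positive enough to produce such a member, for example if
$L$ is $4$-jet ample. Thus the new cases of Theorem~\ref{th:hyp} are $d=3$ and,
above all, $d=2$. We know of no earlier arithmeticity theorem for arbitrary
very ample bundles in odd dimension. (In even dimension the form is
alternating and Janssen's theorem \cite{Janssen} is available; see
\cite{Schnell}.) The finite groups of Theorem~\ref{th:3folds} are described by
Lvovski \cite{Lvovski}.

We also rely on Ebeling's theorem, but we do not look for a member of $|L|$
with an exceptional singularity. We find the vanishing cycles of such a
singularity near members that are singular along a subvariety or are
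non-reduced. For $d=1$ these members are supplied by the differentiation
lemma of Ein, K\"uchle and Lazarsfeld \cite{EKL}.

The case $d=1$ is not settled in full. Our proofs say nothing about threefolds
with $h^0(L)\le372$, and in dimension $n\ge5$ they need the additional
hypotheses of Theorem~\ref{th:nfolds}. The constant $373$ comes from a crude
count and can probably be lowered.

Section~\ref{sec:survey} collects the known results that we use.
Section~\ref{sec:limits} gives criteria for maximal monodromy.
Theorem~\ref{th:hyp} is proved in Section~\ref{sec:hyp}, and the other two
theorems in Section~\ref{sec:d=1}.

\section{Notation and conventions}

Varieties are irreducible and defined over $\C$. We put $V=H^0(X,L)$ and embed
$X$ by $V$, except in Section~\ref{sec:hyp}, where an embedding is given. In
local computations we divide sections by a fixed non-vanishing section and
treat them as functions. We write $\langle M\rangle$ for the linear span of a
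projective variety $M$ and $T_pM$ for its embedded Zariski tangent space.
Conics are smooth.

Let $W$ be a finite-dimensional space of sections of a line bundle on $M$, and
let $p\in M$ be a smooth point. Then $W_{p,j}\subset W$ denotes the subspace of
sections of multiplicity at least $j$ at $p$, and $\Bs W_{p,j}$ its base locus.
Taking initial forms, we regard
\[
R_j(W,p)=W_{p,j}/W_{p,j+1}
\]
as a space of forms of degree $j$ in $\dim M$ variables.

On the middle homology of a complex manifold of dimension $2k$ we always use
the intersection form multiplied by $(-1)^k$.

\section{A survey of known results}\label{sec:survey}

Everything in this section is known. For Picard--Lefschetz theory, global and
local, see \cite{Lamotke,AGV}.

\subsection{Complete sets of vanishing cycles}
The set $\Delta$ is the orbit of any of its elements under $\Gamma$, and the
pair $(\Lambda,\Delta)$ is locally constant in smooth families of embedded
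varieties. Let $K$ be the orthogonal sum of the root lattice $A_2$ and two
unimodular hyperbolic planes.

\begin{definition}
A subset of an abelian group $H$ with a symmetric bilinear form is
\emph{complete} if it contains the images of all vectors of square $2$ under
some form-preserving homomorphism $K\to H$.
\end{definition}

Such a homomorphism to an integral lattice is a primitive embedding, because
$K$ has discriminant~$3$.

\begin{theorem}[Ebeling {\cite{Eb84}, \cite[Chapter~5]{Eb87}}]\label{Ebeling}
\textup{(a)} If $\Delta\subset\Lambda$ is complete, then $(X,L)$ has maximal
monodromy.

\textup{(b)} The vanishing cycles of each of Arnold's fourteen exceptional
unimodal singularities, in an odd number of variables, form a complete subset
of its Milnor lattice.
\end{theorem}

We need four of the fourteen. They are listed in Table~\ref{table}. For $n>3$
one adds the squares of $n-3$ further variables of weight $1/2$.

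\begin{table}[ht]
\caption{Four exceptional singularities}\label{table}
\begin{tabular}{|c|l|l|}
\hline
Type & Normal form & Weights of $x,y,z$\\
\hline
$E_{12}$ & $x^2+y^3+z^7$ & $1/2,\ 1/3,\ 1/7$\\
$W_{12}$ & $x^2+y^4+z^5$ & $1/2,\ 1/4,\ 1/5$\\
$U_{12}$ & $x^3+y^3+z^4$ & $1/3,\ 1/3,\ 1/4$\\
$S_{11}$ & $x^2z+xy^2+z^4$ & $3/8,\ 5/16,\ 1/4$\\
\hline
\end{tabular}
\end{table}

\subsection{Finite monodromy groups}\label{sec:finite}
If $\Lambda$ consists of classes of Hodge type $(k,k)$, it is definite by the
Hodge--Riemann relations. Then $\Gamma$ is finite, and by Deligne
\cite[Expos\'e~XIX]{SGA7} it is trivial or a Weyl group of type $A$, $D$ or $E$.

For $n=3$ this happens when $H^0(\omega_X\otimes L)=0$. Indeed, adjunction and
Kodaira vanishing then give $h^{2,0}(Y)=h^1(\omega_X)=h^{2,0}(X)$. See
\cite[Proposition~4.2]{Lvovski} for this criterion and the resulting list of
threefolds.

\subsection{Sections of high multiplicity at a general point}
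Part (a) of the next lemma is classical (see \cite{GH}). Part (b) is the
differentiation lemma of \cite[Proposition~2.3]{EKL}, in the form used in
\cite[Lemma~1.3]{Nakamaye}.

\begin{lemma}\label{diff}
Let $p$ be a general point of $M$.

\textup{(a)} The partial derivatives of forms in $R_{j+1}(W,p)$ lie in
$R_j(W,p)$. In particular, $R_j(W,p)=0$ implies $W_{p,j}=0$.

\textup{(b)} If $M$ is smooth and $Z$ is a component of $\Bs W_{p,j}$ through
$p$, then every element of $W_{p,j+i}$ has multiplicity greater than $i$
along~$Z$.
\end{lemma}

\begin{proof}
The spaces $W_{p,j}$ form vector bundles over a dense open set $T\subset M$.
Let $\sigma_p$ be a local section of the bundle $W_{p,j+1}$. Its derivatives
with respect to $p$ lie in $W_{p,j}$, and their classes in $R_j$ are, up to
sign, the partial derivatives of the class of $\sigma_p$. This gives (a).

In (b), $Z$ lies in a component $\mathcal Z\subset M\times T$ of the family of
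base loci that contains the diagonal. So $\mathcal Z$ dominates $M$, and at its
general point the $T$-directions span its normal space. Extend the given
element to a local section of the bundle $W_{p,j+i}$, viewed on $M\times T$.
All its derivatives of order $\le i$ in the $T$-directions vanish on
$\mathcal Z$, so it has multiplicity greater than $i$ along $\mathcal Z$.
\end{proof}

Now let $W$ be the space of linear forms on $\langle M\rangle$, let $e=\dim M$,
and let $p$ be general. Then $R_2(W,p)$ is the second fundamental form of $M$.
We use three facts about it.
\begin{itemize}
\item[(F1)] If it contains no non-degenerate quadric, then $M$ is covered by
lines \cite{GH}.
\item[(F2)] If $M$ is smooth, $e\ge3$, and $M$ is neither linear nor a
$\PP^{e-1}$-scroll over a curve, then it contains a quadric of rank $\ge3$.
This is the theorem that the dual defect of such a variety is at most $e-3$
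\cite[Theorem~3.2]{Ein}.
\item[(F3)] If it is spanned by one quadric of rank $\ge2$, then
$\dim\langle M\rangle=e+1$. Indeed, Lemma~\ref{diff}(a) forces $R_3=0$.
\end{itemize}

\section{Limits of sections}\label{sec:limits}

\subsection{Tame triples}
Let $\Omega\subset\C^n$ be a closed ball or a product of two closed balls, let
$U\subset\C$ be a closed disc with smooth boundary, and let $G$ be holomorphic
near $\Omega$. We call $(\Omega,G,U)$ \emph{tame} if
\begin{itemize}
\item $G$ has no critical points in $\Omega\cap G^{-1}(\partial U)$, and
\item the restriction of $G$ to each boundary stratum of $\Omega$ is a
submersion at all points of $G^{-1}(U)$.
\end{itemize}
These conditions are open. They imply that $G$ has finitely many critical
points over $U$, so a general small perturbation of $G$ is a Lefschetz
fibration over $U$. We call the triple \emph{complete} if the vanishing cycles
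of this fibration form a complete subset of the middle homology of its fibre.

\begin{definition}
The function $G$ is a \emph{limit} if there are sections $s_0,f_\nu\in V$ and
holomorphic open embeddings $\varphi_\nu$ of a neighbourhood of $\Omega$ into
$X\setminus\{s_0=0\}$ such that $(f_\nu/s_0)\circ\varphi_\nu\to G$ uniformly on
that neighbourhood. A germ is a limit if it is a limit on a small ball.
\end{definition}

\begin{lemma}\label{tame}
Let $(\Omega,G,U)$ be tame.

\textup{(a)} Completeness does not depend on the perturbation, and it is
preserved when $G$ is deformed continuously through tame functions.

\textup{(b)} If $G$ has a critical point over $U$ whose own vanishing cycles
form a complete set, then the triple is complete.

\textup{(c)} If the triple is complete and $G$ is a limit, then $\Delta$ is
complete.
\end{lemma}

\begin{proof}
(a) A small convex neighbourhood of $G$ consists of tame functions. Those with
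a degenerate critical point or a repeated critical value over $U$ form a
proper analytic subset. Its complement is connected, and along it the Lefschetz
fibrations are isotopic.

(b), (c) In both cases one Lefschetz fibration is contained in another. In (b)
the smaller one is a Morsification of the singularity. In (c) take $\nu$ large
and perturb $f_\nu$ and $s_0$ so that they span a Lefschetz pencil. By (a) the
triple defined by $(f_\nu/s_0)\circ\varphi_\nu$ is complete, and $\varphi_\nu$
maps its fibres into members of the pencil. Vanishing paths of the smaller
fibration can be moved off the other critical values of the larger one. Hence
the inclusion of fibres, which preserves the intersection form, takes vanishing
cycles to vanishing cycles.
\end{proof}

\subsection{Heavy germs}
We call a germ at $0\in\C^n$ \emph{heavy} if, in some local coordinates and for
one of the weight systems of Table~\ref{table}, every monomial of its Taylor
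series has weight at least~$1$. Its critical point need not be isolated.

\begin{lemma}\label{heavy}
Let $(\Omega,G,U)$ be tame, with $0$ interior to both $\Omega$ and $U$. If the
germ of $G$ at $0$ is heavy, then the triple is complete. Consequently, if some
heavy germ with an isolated critical point is a limit, then $\Delta$ is
complete.
\end{lemma}

\begin{proof}
Let $E$ be the corresponding normal form. For small general $\eta$, the part of
weight $1$ of $G+\eta E$ has an isolated critical point. So $G+\eta E$ is
semi-quasihomogeneous and is joined to $E$ by a $\mu$-constant family. Apply
Theorem~\ref{Ebeling}(b) and Lemma~\ref{tame}(a),(b). For the last assertion,
take a Milnor ball and a small disc, and apply Lemma~\ref{tame}(c).
\end{proof}

\subsection{Non-isolated critical points}
Let $f$ be a germ with critical locus $Z$. \emph{Thom's condition} holds at a
smooth point $p\in Z$ if every limit of hyperplanes $\ker df(p_\nu)$, where
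$p_\nu\to p$ and $p_\nu\notin Z$, contains the tangent space to $Z$ at $p$. It
holds outside a nowhere dense analytic subset of $Z$ \cite{Hironaka}.

The next proposition says that a small perturbation of $f$ matters only through
its restriction to $Z$. The argument is of the kind introduced by Iomdin
\cite{Iomdin}.

\begin{proposition}\label{Iomdin}
Let $f,g,g'$ be holomorphic near $0\in\C^n$ and vanish at $0$. Let $Z$ be the
critical locus of $f$. Suppose that
\begin{enumerate}
\item $Z\setminus\{0\}$ is smooth and Thom's condition holds along it;
\item $g=g'$ on $Z$, and $g|_{Z\setminus\{0\}}$ has no critical points;
\item for all small $\eps>0$, the function $f+\eps g$ is a limit on a fixed
neighbourhood of $0$, and the germ $f+\eps g'$ is heavy.
\end{enumerate}
Then $\Delta$ is complete.
\end{proposition}

\begin{proof}
Choose a ball $\Omega$ centred at $0$ whose boundary is transversal to
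$f^{-1}(0)\setminus Z$, to $Z$, and to $Z\cap g^{-1}(0)$. We may assume that the
\L ojasiewicz inequality $|f|^\theta\le C|df|$, with $\theta<1$, holds on
$\Omega$. For $p\in\partial\Omega$ let $H_p$ be the complex hyperplane tangent
to $\partial\Omega$, and for $p\in Z\setminus\{0\}$ let $\tau_p$ be the tangent
space to $Z$. By compactness there is a disc $U$ centred at $0$ such that
\begin{equation}\label{eq:U}
dg\ne0\text{ on }\tau_p\cap H_p\quad
\text{whenever } p\in Z\cap\partial\Omega,\ g(p)\in U.
\end{equation}

Put $g_s=(1-s)g+sg'$. By Lemmas~\ref{tame} and~\ref{heavy}, it suffices to show
that for small $\eps$ all the triples $(\Omega,f+\eps g_s,\eps U)$, with
$0\le s\le1$, are tame. If not, there are $\eps_\nu\to0$, functions
$F_\nu=f+\eps_\nu g_{s_\nu}$ and points $p_\nu\to p$ in $\Omega$ such that either
\begin{itemize}
\item[(i)] $dF_\nu(p_\nu)=0$ and $F_\nu(p_\nu)\in\eps_\nu\partial U$, or
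\item[(ii)] $p_\nu\in\partial\Omega$, $dF_\nu(p_\nu)$ vanishes on $H_{p_\nu}$,
and $F_\nu(p_\nu)\in\eps_\nu U$.
\end{itemize}
In both cases $f(p)=0$ and $p\in Z$; in case (ii) this uses the transversality
of $f^{-1}(0)\setminus Z$ to $\partial\Omega$.

We claim that $|df(p_\nu)|=O(\eps_\nu)$. This is clear in case (i). In case
(ii), every limit of the hyperplanes $\ker df(p_\nu)$ contains $\tau_p$ and so
differs from $H_p$. Hence $|df(p_\nu)|$ is bounded by a constant times the norm
of its restriction to $H_{p_\nu}$, which is $O(\eps_\nu)$.

The \L ojasiewicz inequality now gives $f(p_\nu)=o(\eps_\nu)$. So
$g(p)\in\partial U$ in case (i) and $g(p)\in U$ in case (ii), and in both cases
$p\ne0$. By Thom's condition, every limit of the bounded sequence
$df(p_\nu)/\eps_\nu$ vanishes on $\tau_p$. Since $g_s=g$ on $Z$, we find that
$dg(p)$ vanishes on $\tau_p$ in case (i) and on $\tau_p\cap H_p$ in case (ii).
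This contradicts hypothesis (2) and \eqref{eq:U}, respectively.
\end{proof}

\section{Hypersurface sections}\label{sec:hyp}

Here $X\subset\PP^N$ and $L=\Oo_X(d)$ with $d\ge2$. We may assume that
$\langle X\rangle=\PP^N$.

\subsection{Linear spaces and quadrics}
The next statement is covered by Beauville's results; we include the short
argument.

\begin{proposition}\label{easy}
The set $\Delta$ is complete in the following cases:
\begin{enumerate}
\item $X$ is linear, $d\ge3$, and $(n,d)\ne(3,3)$;
\item $X$ is a quadric and $d\ge3$;
\item $X$ is a hypersurface of degree at least $3$ and $d=2$.
\end{enumerate}
\end{proposition}

\begin{proof}
Give $x_1$ weight $1/4$, give $x_2,x_3$ weight $1/3$, and give $x_4,\dots,x_n$
weight $1/2$. In case (1), apply Lemma~\ref{heavy} to the normal form of
$U_{12}$ if $d\ge4$, and to
\[
x_2^3+x_3^3+x_4x_1^2+x_4^2+\dots+x_n^2
\]
if $d=3$ and $n\ge5$.

For (2) and (3), let $Q\subset\PP^{n+1}$ be the quadric
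$q=x_0x_{n+1}-\sum_{i=1}^nx_i^2=0$, and let $e\ge3$. Consider the forms of
degree $e$ in the ideal $(q,x_2^3,\dots,x_n^3,x_{n+1}^2)$. Their only common
zero is $o=(1:0:\dots:0)$, and $qx_0^{e-2}$ is non-singular at $o$. So a general
such form defines a smooth hypersurface $T$, and $T\cap Q$ is singular only at
$o$. In the coordinates $x_1,\dots,x_n$ on $Q$, the equation of $T\cap Q$ is
heavy. Its equation on $T$ is the same up to a unit and a change of
coordinates, so it is heavy too. Lemma~\ref{heavy} applies to $(Q,\Oo(e))$ and to
$(T,\Oo(2))$. Since the smooth hypersurfaces of a given degree form a connected
family, we are done.
\end{proof}

\subsection{Degree at least three}
\begin{proposition}\label{d>=3}
If $d\ge3$ and $\deg X\ge3$, then $\Delta$ is complete.
\end{proposition}

\begin{proof}
Let $C=X\cap\{x_1=\dots=x_{n-1}=0\}$ be a smooth curve section. Choose $p\in C$
and local coordinates $(x_1,\dots,x_{n-1},z)$ at $p$. A general plane projection
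of $C$ lies on at most one cubic, so forms of degree $d$ cut on $C$ a space of
dimension at least $9$. Hence some form $g$ is non-zero on $C$ and vanishes
there to order at least $7$ at $p$. Substitute $x_i/\nu$ for $x_i$ in the
sections $\nu^2(x_1^2+\dots+x_{n-2}^2)+\nu^3x_{n-1}^3+g$. As $\nu\to\infty$ we
obtain the limit
\[
x_1^2+\dots+x_{n-2}^2+x_{n-1}^3+g|_C(z).
\]
It has an isolated critical point and is heavy for the weights of $E_{12}$.
\end{proof}

\subsection{Quadric sections}
\begin{proposition}\label{d=2}
Let $d=2$, and suppose that $X$ is not a linear space, a hypersurface, or a
$\PP^{n-1}$-scroll over a curve. Then $\Delta$ is complete.
\end{proposition}

\begin{proof}
We construct a cuspidal curve section and perturb a quadric that is singular
along it.

Let $p\in X$ be general. By (F2) and (F3) there are linear forms $u,u_1$
vanishing on $T_pX$ whose quadratic parts $q,q_1$ at $p$ are not proportional,
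with $q$ of rank at least $3$. General linear forms $x_4,\dots,x_n$ vanishing at
$p$ cut out a smooth threefold germ $(M,p)$. On its tangent space, $q$ is
non-degenerate and $q_1$ is not a multiple of $q$. Choose a tangent vector $v$
to $M$ with $q(v)=0\ne q_1(v)$. Then choose linear forms $t_0,y,z$ that are
coordinates on $(M,p)$ with $q=y^2+t_0z$ and $v=\partial/\partial z$.

Put $t=t_0+\lambda u_1$. In the coordinates $(t,y,z)$ on $M$,
\[
u=y^2+tz+(\text{terms of degree}\ge3).
\]
The coefficient of $z^3$ is a constant minus $\lambda q_1(v)$, so it is non-zero
for general $\lambda$. Thus the germ $Z=\{t=u=0\}\subset M$ is an ordinary cusp.
On its normalization $z$ has order $2$, $y$ has order $3$, and $u_1$ has
order~$4$.

Let $C$ be the irreducible projective curve whose germ at $p$ is $Z$. If $C$
lay in a plane, that plane would be $T_pC\subset T_pX$, and $u_1$ would vanish
on $C$. So $C$ is not planar. Being singular, it is not a rational normal curve,
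so $\deg C\ge4$. A general projection of $C$ to $\PP^3$ therefore lies on at most
two independent quadrics, and quadrics cut on $C$ a space of dimension at
least~$8$.

The orders less than $8$ that occur on $Z$ are $0,2,3,\dots,7$, seven in all.
So there is a quadric $g$ that is non-zero on $Z$ and has order at least $8$
there. The functions of order at least $8$ form the ideal $(z^4,yz^3)$ of
$\Oo_{Z}$. Hence $g$ agrees on $Z$ with a germ
$g'=\alpha z^4+\beta yz^3$.

Use $(t,y,z,x_4,\dots,x_n)$ as coordinates on $X$, and put
\[
f=x_4^2+\dots+x_n^2+(tu)|_M .
\]
Substituting $x_i/\nu$ for $x_i$ in the quadrics $\nu^2\sum x_i^2+tu+\eps g$
shows that $f+\eps g|_M$ is a limit. On $M$, the surface $t=0$ is smooth and the
surface $u=0$ is singular only at $p$, so the critical locus of $f$ is the
curve $Z$. Hypotheses (1) and (2) of Proposition~\ref{Iomdin} thus hold near
$p$. Finally,
\[
tu=ty^2+t^2z+t\cdot(\text{terms of degree}\ge3).
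\]
Giving $t,y,z$ the weights $3/8$, $5/16$, $1/4$ of $S_{11}$, we see that
$f+\eps g'$ is heavy. Proposition~\ref{Iomdin} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:hyp}]
Propositions~\ref{easy}, \ref{d>=3}, \ref{d=2} and Theorem~\ref{Ebeling}(a)
cover all cases except the listed ones. For quadrics, intersections of two
quadrics and cubic surfaces, finiteness is classical
\cite[Expos\'e~XIX]{SGA7}.

If $X$ is a scroll over a curve $B$ and $d=2$, a general $Y$ is fibred over $B$
in quadrics of odd dimension $2k-1$. Let $Y^\circ\to B^\circ$ be its restriction
to an affine open set over which it is smooth. The fibres have the rational
cohomology of $\PP^{2k-1}$, so
$H^{2k}_c(Y^\circ)=H^2_c(B^\circ)\otimes H^{2k-2}(\PP^{2k-1})$ is of type
$(k,k)$. So is $H^{2k}$ of each of the finitely many remaining quadrics. Hence
$H^{2k}(Y)$ is of type $(k,k)$, and $\Gamma$ is finite by
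Section~\ref{sec:finite}.
\end{proof}

\section{Hyperplane sections}\label{sec:d=1}

Now $L$ is an arbitrary very ample bundle and $x$ is a general point of $X$.

\subsection{Base loci of codimension at least two}

\begin{proposition}\label{codim2}
Suppose that $X$ is not covered by lines and that $h^0(L)>\binom{5n-5}{n}$. Then
either $\Delta$ is complete, or $\Bs V_{x,4n-4}$ contains a prime divisor
through~$x$.
\end{proposition}

\begin{proof}
The bound on $h^0(L)$ gives $V_{x,4n-4}\ne0$. Let $e_j$ be the dimension of
$\Bs V_{x,j}$ at $x$. If $e_4=0$, then by Bertini's theorem a general element of
$V_{x,4}$ has an isolated critical point at $x$. It is heavy for the weights of
$U_{12}$, and Lemma~\ref{heavy} applies.

So we may suppose that
\[
1\le e_4\le e_8\le\dots\le e_{4n-4}\le n-2 .
\]
There are $n-1$ terms, so $e_j=e_{j+4}=e$ for some $j$. A component $Z$ of
$\Bs V_{x,j}$ of dimension $e$ through $x$ is then also a component of
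$\Bs V_{x,j+4}$. Let $f\in V_{x,j+4}$ be general, and let $p\in Z$ be general.
By Bertini's theorem, the critical locus of $f$ near $p$ is $Z$, and Thom's
condition holds there. By Lemma~\ref{diff}(b), $f$ has multiplicity at least $5$
along $Z$.

No line on $X$ passes through $x$, so $Z$ is not covered by lines. By (F1) there
is a section $g$ vanishing at $p$ such that $g|_Z$ has a non-degenerate critical
point at $p$. Choose coordinates $(z_1,\dots,z_e,w_1,\dots,w_{n-e})$ at $p$ with
$Z=\{w=0\}$, and put $g'=g(z,0)$. Give $w_1$ and $w_2$ the weights $1/4$ and
$1/5$, and all other coordinates the weight $1/2$. These are the weights of
$W_{12}$, and $f+\eps g'$ is heavy for them. Since $f+\eps g\in V$,
Proposition~\ref{Iomdin} applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:nfolds}]
Here $V_{x,4n-3}\ne0$. By Lemma~\ref{diff}(b), a prime divisor through $x$ in
$\Bs V_{x,4n-4}$ would be a multiple component of a member of $|L|$. This is
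impossible for general $x$. Apply Proposition~\ref{codim2} and
Theorem~\ref{Ebeling}(a).
\end{proof}

\subsection{Threefolds with a fixed surface}
From now on $n=3$, $h^0(L)\ge373$ and $H^0(\omega_X\otimes L)\ne0$.

\begin{lemma}\label{conics}
No line and only finitely many conics on $X$ pass through a general point.
\end{lemma}

\begin{proof}
A line or conic $C$ through a general point is free. So its deformations through
that point form a smooth family of dimension $-K_X\cdot C-2\ge0$
\cite[II.3]{Kollar}. Moreover $C$ is not contained in a fixed member of
$|\omega_X\otimes L|$, whence $-K_X\cdot C\le\deg C\le2$.
\end{proof}

By Proposition~\ref{codim2}, we may assume for the rest of the paper that
$\Bs V_{x,8}$ contains a surface through $x$. The proof of the next lemma uses an
idea of Hwang and Keum \cite{HK}.

\begin{lemma}\label{pencil}
There is a dominant rational map from $X$ to a curve whose general fibre $F$ is
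irreducible and is a component of multiplicity at least $8$ of a member of $|L|$.
\end{lemma}

\begin{proof}
For $x$ in a suitable dense open set $X^\circ$, let $\mathfrak F(x)$ be the finite
non-empty set of irreducible surfaces through $x$ in $\Bs V_{x,8}$. Take
$F\in\mathfrak F(x)$, and let $\phi$ be the initial form of its equation at $x$.
By Lemma~\ref{diff}(b), for $j\ge8$ all forms in $R_j(V,x)$ are divisible by
$\phi^{j-7}$. So $\dim R_j(V,x)\le\binom92=36$, and
\[
\dim V/V_{x,15}\le\tbinom{10}{3}+7\cdot36=372 .
\]
Hence there is a non-zero $\sigma\in V_{x,15}$, and it has multiplicity at least
$8$ along~$F$.

Let $y\in F\cap X^\circ$ lie on no other component of the divisor of $\sigma$.
Then $\sigma\in V_{y,8}$, so $\mathfrak F(y)=\{F\}$. It follows that
$\mathfrak F(y)$ is a single surface for general $y\in X$. The rational map
$y\mapsto\mathfrak F(y)$ to the Chow variety has these surfaces as its general
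fibres.
\end{proof}

Fix a general fibre $F$, and a section $\sigma\in V$ of multiplicity exactly
$m\ge8$ along it. Write the divisor of $\sigma$ as $mF+R$. Let $W$ be the space of
linear forms on $\langle F\rangle$. A general point of $F$ is a general point of
$X$, so Lemma~\ref{conics} applies to it.

\begin{lemma}\label{span}
The spaces $T_pF$, $p\in\Sing F$, do not span $\langle F\rangle$.
\end{lemma}

\begin{proof}
By generic smoothness, $\Sing F$ lies in the indeterminacy locus $B$ of the map
of Lemma~\ref{pencil}, and $B$ lies in every general fibre. Fix a non-zero
section $\sigma_0$ vanishing doubly on one such fibre. Its hyperplane contains
$T_pX$ for every $p\in B$, and hence $T_pF$ for every $p\in\Sing F$. But it does
not contain the general fibre~$F$.
\end{proof}

Near a smooth point $p$ of $F$, let $t$ be an equation of $F$, write
$\sigma=t^m\rho$, and put $r=\rho|_F$.

\begin{lemma}\label{parabolic}
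Let $g\in W_{p,2}$ have quadratic part of rank at most $1$. If the function
$G=t^mr+g$ has an isolated critical point at $p$, then $\Delta$ is complete. This
applies, in particular, if $r(p)\ne0$ and $g$ has an isolated critical point
on~$F$.
\end{lemma}

\begin{proof}
Extend $g$ to an element of $V$, and substitute $t/\nu$ for $t$ in
$\nu^m\sigma+g$. This shows that $G$ is a limit. Choose coordinates $y,z$ on $F$
in which the quadratic part of $g$ is a multiple of $y^2$. With the weights
$1/2,1/3,1/7$ for $y,z,t$, the germ $G$ is heavy. Apply Lemma~\ref{heavy}.
\end{proof}

\subsection{Fibres lying in $\PP^3$}

\begin{proposition}\label{P3}
If $\dim\langle F\rangle\le3$, then $\Delta$ is complete.
\end{proposition}

\begin{proof}
The surface $F$ is not covered by lines, so it spans $\PP^3$ and has degree at
least~$3$. By Lemma~\ref{span} it is smooth. Its Gauss map is therefore finite,
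and its plane sections are reduced. Its parabolic points are cut out by the
Hessian, so they include an irreducible curve $P$. Let $p\in P$ be general, and
let $g$ be the equation of $T_pF$. If $P\not\subset R$, then
Lemma~\ref{parabolic} applies.

Suppose that $P\subset R$, and let $F'$ be another general fibre. The effective
divisor $R|_F+mF'|_F$ is algebraically equivalent to a plane section. On a smooth
surface in $\PP^3$ this means that it is the section by some plane $\Pi$. So it is
reduced, and $r$ is part of a coordinate system $(r,y)$ on $F$ at $p$, with
$P=\{r=0\}$.

The curve $P$ is not a line. Indeed, the Gauss map is non-constant along any line
on $F$, and a point of the line where this restriction is unramified is not
parabolic. So $P$ spans $\Pi$. Also $\Pi\ne T_pF$, because $\Pi\cap F$ is smooth at
$p$. Hence $g(0,y)\not\equiv0$.

At a critical point of $G=t^mr+g(r,y)$ we have $t=0$ or $r=0$. If $t=0$, then
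$dg=0$, which near $p$ happens only at $p$. If $r=0$, then
$\partial_yg(0,y)=0$ gives $y=0$, and $\partial_rG=t^m$ gives $t=0$. So the
critical point is isolated, and Lemma~\ref{parabolic} applies again.
\end{proof}

\subsection{Double curves of degree at least three}
A plane curve may have no flexes. The next lemma provides a substitute. Its proof
uses a standard move from the Clebsch--Hurwitz theory of coverings.

\begin{lemma}\label{Hurwitz}
Let $Z$ be an irreducible projective curve of degree $e\ge3$, and let
$\Sigma\subset Z$ be a finite set containing $\Sing Z$. Then there are linear forms
$s_0,s_1$ and a closed disc $D\subset Z\setminus\Sigma$, on which $s_0\ne0$, such
that $h=s_1/s_0$ is a three-sheeted branched covering of $D$ onto a closed disc
$U'\subset\C$ with real analytic boundary, unbranched over $\partial U'$.
\end{lemma}

\begin{proof}
After a general projection and an enlargement of $\Sigma$, we may assume that
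$Z\subset\PP^2$. A general tangent line misses $\Sigma$, has contact $2$ at one
point $p_1$, and is transversal to $Z$ elsewhere. Let $p_0$ be one of its other
points on $Z$. This point moves with $p_1$, so its tangent line has the same
properties.

Project $Z$ from a general point $o$ close to $p_0$, and compare with the
projection from $p_0$. Let $U_0\subset\PP^1$ be a small disc around the direction of
the tangent at $p_0$. Over the complement of $U_0$, the new covering consists of a
trivial sheet near $p_0$, numbered $1$, and a connected covering of degree $e-1$.
Over $U_0$ it has two simple branch points, given by the two tangents from $o$ that
touch $Z$ near $p_0$. Both exchange sheet $1$ with one and the same other sheet. So
for a suitable system of disjoint arcs from a base point to the branch points, the
monodromies are
\[
(\tau,\tau,\gamma_1,\dots,\gamma_l),\qquad\tau=(1\,2),
\]
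where the $\gamma_i$ fix $1$ and generate a group transitive on $\{2,\dots,e\}$. One
of the $\gamma_i$ is a transposition $(a\,b)$, given by the tangent from $o$ that
touches $Z$ near~$p_1$.

Since $\tau^2=1$, the first two arcs can be moved together past the others without
changing the $\gamma_i$. Such moves conjugate $\tau$ by any element of the group
generated by the $\gamma_i$. So we may assume that $\tau=(1\,a)$.

Take the first arc and the arc with monodromy $(a\,b)$. Their end points are not
images of points of $\Sigma$, so we may perturb both arcs to miss the image of
$\Sigma$. Let $U'$ be a thin neighbourhood of their union, and choose the coordinate
on $\PP^1$ so that $\infty\notin U'$. The sheets $1,a,b$ form a component $D$ over
$U'$ with two simple ramification points, and $D$ is a disc by the Riemann--Hurwitz
formula.
\end{proof}

\begin{proposition}\label{double}
Let $Z\subset F$ be an irreducible curve of degree at least $3$ that is not contained
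in $R\cup\Sing F$. If some $g\in W$ vanishes to order exactly $2$ along $Z$, then
$\Delta$ is complete.
\end{proposition}

\begin{proof}
Choose rational functions $\zeta,y,t$ on $X$ that are local coordinates at a general
point of $Z$, with $F=\{t=0\}$ and $Z=\{y=t=0\}$. Let $\Sigma\subset Z$ be a finite
set outside which this remains true and $\sigma/t^m$ and $(g/y^2)|_F$ do not vanish.
Take $s_0,h,D,U'$ from Lemma~\ref{Hurwitz}.

The coordinates identify a neighbourhood of $D$ in $X$ with the product of a
neighbourhood of $D$ in $Z$ and a polydisc. We can extract roots of units there. So,
after extending $g$ to an element of $V$ and multiplying $y$ and $t$ by units, we have
\[
\sigma/s_0=t^m,\qquad g/s_0\equiv y^2\pmod t .
\]
Substitute $(y/\nu,t/\nu^3)$ for $(y,t)$ in $\nu^{3m}\sigma+\nu^2g+\eps s_1$. We
conclude that $y^2+t^m+\eps h$ is a limit on $\Omega=D\times B$, where $B$ is the unit
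ball of $\C^2$.

Subtracting a constant from $h$, we may assume that $0$ is interior to $U'$. Identify
$D$ with the unit disc, with coordinate $z$. Then $h=\psi\circ b_1$, where $\psi$ is a
Riemann map onto $U'$ with $\psi(0)=0$, and $b_1$ is a Blaschke product of degree $3$.
Multiplying its zeros by $s\in[0,1]$ gives Blaschke products $b_s$, with $b_0=cz^3$.
Put $h_s=\psi\circ b_s$. Let $U$ be a disc in the interior of $U'$ whose interior
contains the critical values of all the $h_s$.

For small $\eps$, all the triples $(\Omega,\ y^2+t^m+\eps h_s,\ \eps U)$ are tame. On
$D\times\partial B$ this holds because the curve $y^2+t^m=0$ is transversal to
$\partial B$. Elsewhere the derivative in $(y,t)$ is non-zero unless $y=t=0$. On
$D\times\{0\}$ we have $h_s(\partial D)\cap U=\varnothing$, and no critical value of
$h_s$ lies on $\partial U$.

For $s=0$ the function is $y^2+t^m+\eps\psi(cz^3)$, which is heavy for the weights of
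$E_{12}$. Apply Lemmas~\ref{heavy} and~\ref{tame}.
\end{proof}

\subsection{Fibres not lying in $\PP^3$}

\begin{proposition}\label{P4}
If $\dim\langle F\rangle\ge4$, then $\Delta$ is complete.
\end{proposition}

\begin{proof}
Suppose not. Let $p\in F$ be general, and write $R_j=R_j(W,p)$. By (F1), $R_2$
contains a non-degenerate quadric, and by (F3), $\dim R_2\ge2$. So $R_2$ contains a
non-zero square.

Let $g\in W_{p,2}$ be any section whose initial form is a non-zero square. By
Lemma~\ref{parabolic} its critical point is not isolated. So near $p$ it is a unit
times the square of the equation of a curve $Z$ that is smooth at $p$. This curve is
not a line, and by Proposition~\ref{double} its degree is less than~$3$. Thus:
\begin{itemize}
\item[$(*)$] every section whose initial form at $p$ is a non-zero square vanishes
doubly on a conic through~$p$.
\end{itemize}
We show that $(*)$ is incompatible with Lemmas~\ref{conics} and~\ref{span}.

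\emph{Step 1: $R_2$ is spanned by two squares, and $\dim W=5$.} Only finitely many
conics pass through $p$, so $R_2$ contains only finitely many squares up to scalars.
Hence $\dim R_2=2$, and in suitable coordinates $R_2$ is $\langle y^2,yz\rangle$ or
$\langle y^2,z^2\rangle$.

In the first case, every hyperplane containing $T_pF$ meets the conic tangent to $y=0$
with multiplicity at least $3$, and so contains it. Then $T_pF$ is the plane of this
conic. The conics covering $F$ depend on one parameter, so the tangent planes do too.
This is impossible, as $R_2$ contains a non-degenerate quadric.

So $R_2=\langle y^2,z^2\rangle$. Let $g_1,g_2$ have these initial forms, and let
$Z_1,Z_2$ be their double conics. If $g\in W_{p,3}$, then by $(*)$ infinitely many of
the sections $g_1+\lambda g$ vanish doubly on one and the same conic. So $g$ vanishes
doubly on $Z_1$, and likewise on $Z_2$. Hence $g\in W_{p,4}$, that is, $R_3=0$. By
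Lemma~\ref{diff}(a), $W_{p,3}=0$ and $\dim W=5$.

\emph{Step 2: a parametrization of $F$.} On a resolution $\tilde F$ of $F$, the curves
$Z_1$ and $Z_2$ are smooth rational curves of non-negative self-intersection. A positive
self-intersection would give infinitely many conics through $p$. So $Z_1$ and $Z_2$ are
fibres of two different rulings of $\tilde F$. Since $g_1$ has degree $2$ on $Z_2$, we get
$Z_1\cdot Z_2=1$. The two rulings therefore define a birational morphism
$\tilde F\to\PP^1\times\PP^1$, and
\[
W\subset\C[s]_{\le2}\otimes\C[u]_{\le2},
\]
where $s,u$ are coordinates on the two factors. We regard these polynomials as binary
forms, so zeros at infinity are counted.

For general $a$ and $b$, the space $W$ contains non-zero elements
\[
g_a=(s-a)^2c_a(u),\qquad g'_b=(u-b)^2c'_b(s).
\]
By Step~1, each is determined up to a scalar by its double factor. The elements of $W$
vanishing on the conic $u=b$ form a space of dimension $5-3=2$. It is spanned by $g'_b$
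and $\partial g'_b/\partial b$.

\emph{Step 3: $c_a$ and $c'_b$ are constant up to scalars.} Suppose that $c_a$ has a zero
$b$ that moves with $a$. Then $g_a$ is a linear combination of $g'_b$ and
$\partial g'_b/\partial b$. If the zero is simple, comparing the coefficients of $u-b$
shows that $c'_b$ is proportional to $(s-a)^2$. By uniqueness $g'_b$ is then proportional
to $g_a$, so the zero is double after all.

Thus $g_a$ and $g'_b$ are both proportional to $(s-a)^2(u-b)^2$, and $a$ and $b$ determine
each other. After a projective change of $u$ we have $b=a$. The polynomials
$(s-a)^2(u-a)^2$ span a space of dimension $5$, which must be $W$. They are symmetric in
$s$ and $u$, so $W$ does not define a birational map, a contradiction. The same argument
applies to~$c'_b$.

\emph{Step 4: conclusion.} We now have
\[
W=c(u)\,\C[s]_{\le2}+c'(s)\,\C[u]_{\le2}.
\]
If both $c$ and $c'$ are squares, move their zeros to infinity. Then
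$W=\langle1,s,s^2,u,u^2\rangle$, and general lines of the $(s,u)$-plane map to conics.
This contradicts Lemma~\ref{conics}.

So we may assume that $c'$ has two distinct zeros. Dividing by $cc'$, we see that $F$ is
the closure of a product of two affine conics in $\C^2\times\C^2$, the first of which is a
hyperbola. In suitable coordinates on $\PP^4$, it is the complete intersection
\[
x_1x_2=x_0^2,\qquad q(x_0,x_3,x_4)=0,
\]
with $q$ non-degenerate. It is singular at $(0:1:0:0:0)$ and at $(0:0:1:0:0)$, with tangent
spaces $\{x_2=0\}$ and $\{x_1=0\}$. These span $\PP^4$, which contradicts
Lemma~\ref{span}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:3folds}]
If $H^0(\omega_X\otimes L)=0$, then $\Lambda$ is definite by Section~\ref{sec:finite}, so
both $\Gamma$ and $O(\Lambda)$ are finite. Otherwise Lemma~\ref{conics} and
Propositions~\ref{codim2}, \ref{P3} and~\ref{P4} show that $\Delta$ is complete, and
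Theorem~\ref{Ebeling}(a) gives the result.
\end{proof}

\end{document}
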